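\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\II}{\mathrm{I\!I}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\intr}{Int}

\begin{document}
\title[Positive Ricci Curvature in Dimensions Six and Seven]{Positive Ricci Curvature on Simply-Connected Manifolds of Dimensions Six and Seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
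We show that every closed, simply-connected 6-manifold admits a metric of positive Ricci curvature, and that so does every closed, simply-connected 7-manifold with torsion-free second homotopy group. No spin condition is needed, and the metrics can be chosen to be core metrics. The main tool is a surgery theorem for positive Ricci curvature whose hypotheses are purely topological.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Gromov and Lawson \cite{GL80} deduced from their surgery theorem that all closed, simply-connected manifolds of dimensions 5, 6 and 7 carry metrics of positive scalar curvature. Reiser \cite[Section 1]{Re23} points out that the same might be true for positive Ricci curvature. In this article we confirm this in dimension 6, and in dimension 7 when the second homotopy group is torsion-free.

In dimension 6 the classical examples come from bundles, Lie group actions, Fano varieties and connected sums of products of spheres; see the list in \cite[Section 5.1]{Re23}. Further infinite families, all with torsion-free homology, were obtained by plumbing in \cite{Re23,Re24a}. In dimension 7, Crowley and Wraith \cite{CW17} treated all 2-connected manifolds, and Wang \cite{Wg18} treated the simply-connected spin manifolds with the cohomology ring of $S^2\times S^5$.

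The plumbing constructions rest on the following theorem. It goes back to Sha and Yang \cite{SY91} and Wraith \cite{Wr98}, and in this range of dimensions it is due to Reiser. We write $S^j(\rho)$ for the round sphere of radius $\rho$ and $D^q_R$ for a ball of radius $R$ in $S^q(1)$.

\begin{theorem}[{\cite[Theorem A]{Re23}}]\label{T:SURGERY}
Let $p,q\geq3$, $R\in(0,\pi/2)$ and $T\colon S^{p-1}\to \mathrm{SO}(q)$. Then there is $\kappa>0$ with the following property. If a Ricci-positive $(p+q-1)$-manifold contains $S^{p-1}(\rho)\times D^q_R$ isometrically with $\rho<\kappa$, then surgery on this sphere, with framing twisted by $T$, yields a Ricci-positive manifold. Outside an arbitrarily small neighborhood of the product the new metric is a multiple of the old one.
\end{theorem}

The spheres are thus required to be very small compared to their normal discs. In plumbing constructions this is achieved by taking them to be fibers of bundles. We will achieve it for large links of spheres in prescribed homotopy classes. The resulting metrics are of the following type, introduced by Burdick \cite{Bu19} on the basis of work of Perelman \cite{Pe97}.

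\begin{definition}
A Ricci-positive metric on $M^n$ is a \emph{core metric} if there is an embedded disc $D^n\subseteq \intr(M)$ whose boundary is a round unit sphere and is strictly convex as a boundary component of $M\setminus \intr(D^n)$.
\end{definition}

Our main results are the following.

\begin{theoremAlph}\label{T:SIX}
Every closed, simply-connected 6-manifold admits a core metric. In particular, it admits a metric of positive Ricci curvature.
\end{theoremAlph}

\begin{theoremAlph}\label{T:SEVEN}
Let $M$ be a closed, simply-connected 7-manifold that bounds a compact manifold built from handles of index at most 4. Then $M$ admits a core metric. In particular, every closed, simply-connected 7-manifold with torsion-free $\pi_2$ admits a metric of positive Ricci curvature.
\end{theoremAlph}

The hypothesis of Theorem \ref{T:SEVEN} holds if $M$ is Stein fillable. Bowden, Crowley and Stipsicz \cite[Theorem 1.3]{BCS14} showed that this is the case whenever $\pi_2(M)$ is torsion-free, which gives the last statement. We do not settle the case of 7-manifolds that bound no such handlebody.

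Both theorems follow from a construction that works in all dimensions $n\geq 6$. Its simplest form is stated below, and the form we apply is Proposition \ref{P:MAIN}. A \emph{link} is a finite disjoint union of embedded spheres. It is \emph{trivial} if the spheres bound disjoint discs.

\begin{theoremAlph}\label{T:LINKS}
Let $B$ be a compact $m$-manifold from which $D^m$ is obtained by attaching handles of index at least 3, and let $W\to B$ be an oriented linear $D^2$-bundle. Let $L\subseteq \intr(B)$ be a link of $a$-spheres, $2\leq a\leq m-3$, that is trivial in $D^m$, and let $\tilde L\subseteq\partial W$ be a section over $L$ of the circle bundle of $W$. Then surgery on $\tilde L$, with any framing, yields a manifold with a core metric.
\end{theoremAlph}

Triviality in $D^m$ does not restrict the homotopy classes in $B$, since it can be achieved by changing $L$ inside a ball.

The idea of the proof is to make the spheres small first, while the link is still in standard position, and to create the topology afterwards. For that we remove the cocores of the handles. In the total space this amounts to surgery along a family of short circles, which is a local operation. It is modeled on the Riemannian Schwarzschild metric. For surgery on individual circles this idea appears in \cite{SY91}, \cite{An90} and \cite{Re24b}, and related surgery results for weighted Ricci curvature are proved in \cite{RT24}. The point here is that the family may be parametrized by an arbitrary disc of codimension at least 3.

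The article is structured as follows. Section \ref{S:PREL} collects the gluing results we need. In Section \ref{S:C} we carry out the metric construction and prove Theorem \ref{T:LINKS}. In Section \ref{S:AB}, which is topological, we deduce Theorems \ref{T:SIX} and \ref{T:SEVEN}.

\section{Preliminaries}\label{S:PREL}

All manifolds are smooth, and $ds_j^2$ is the metric of $S^j(1)$. The second fundamental form $\II$ of a boundary is taken so that it is positive for a Euclidean ball, and \emph{convex} means $\II>0$. A boundary component is a \emph{$(\bar g,\nu)$-end} if, after rescaling the metric, it is isometric to $\bar g$ and satisfies $\II>-\nu$. We refer to this rescaling as \emph{normalizing}.

\subsection{Gluing}
We need Perelman's gluing theorem with an explicit smoothing, so we include a proof. Let $G$ be a continuous metric near a compact hypersurface $Y=\{y=0\}$, possibly with boundary, that agrees with smooth metrics $G_\pm$ on $\{\pm y\geq0\}$. Extend $G_-$ across $Y$ and write $G=G_-+\max(y,0)T$ with $T$ smooth. Fix a smooth function $\xi$ with $\xi(s)=\max(s,0)$ for $|s|\geq1$ and $\xi''>0$ on $(-1,1)$, and set
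\begin{equation}\label{EQ:SMOOTH}
G_\eta=G_-+\eta\,\xi(y/\eta)\,T.
\end{equation}

\begin{lemma}[{\cite[Section 4]{Pe97}}]\label{L:GLUE}
If $G_\pm$ are Ricci-positive and the sum of the second fundamental forms of the two sides is positive definite, then $G_\eta$ is Ricci-positive for small $\eta>0$.
\end{lemma}
\begin{proof}
Let $T^\top$ be the part of $T$ tangent to $Y$. The sum of the second fundamental forms is $-\frac12|dy|T^\top$, so $\mathcal P=-\frac12(|dy|^2T^\top+(\tr T^\top)dy^2)$ is positive definite. For $|y|\leq\eta$ we have
\[\Ric(G_\eta)=\eta^{-1}\xi''(y/\eta)\,(\mathcal P+o(1))+\mathcal R(\xi'(y/\eta))+o(1),\]
where $\mathcal R(s)$, $s\in[0,1]$, is a continuous family of tensors along $Y$ from $\Ric(G_-)$ to $\Ric(G_+)$. The second term is positive where $\xi'$ is close to $0$ or $1$. Elsewhere $\xi''$ has a positive lower bound, and the first term dominates.
\end{proof}

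Using normal collars, the lemma applies to manifolds glued along isometric boundary components. In that case it suffices that the sum is positive semi-definite, since a small conformal change near the boundary increases $\II$ and keeps the boundary metric, cf.\ \cite[Section 3]{Re23}.

We also use the following facts.
\begin{enumerate}
\item[(F1)] On a bundle with compact Ricci-positive base and fiber, whose structure group acts isometrically, connection metrics with sufficiently small fibers are Ricci-positive \cite[9.59 and 9.70]{Be87}. The bound is uniform for compact families of data.
\item[(F2)] A Ricci-positive metric can be changed in any neighborhood of a point so that it stays Ricci-positive and has constant curvature 1 near that point \cite{GY86}, \cite[Theorem 1.10]{Wr02}.
\end{enumerate}

\subsection{Necks and core metrics}
The first lemma is what the construction in the proof of Theorem \ref{T:SURGERY} provides.

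\begin{lemma}[{\cite[Sections 3.2 and 3.3]{Re23}}]\label{L:NECK}
Let $a,b\geq2$, $R\in(0,\pi/2)$, $\nu>0$, and let $\bar g$ be a product of round metrics on $S^a\times S^b$. For all sufficiently small $\rho$, an isometric copy of $S^a(\rho)\times D^{b+1}_R$ in a Ricci-positive $(a+b+1)$-manifold can be replaced by a cylinder $[0,1]\times S^a\times S^b$ so that the result is Ricci-positive and its new boundary component is a $(\bar g,\nu)$-end. The metric is unchanged outside an arbitrarily small neighborhood of the product.
\end{lemma}

\begin{lemma}[{cf.\ \cite[Theorem C]{Bu20}}]\label{L:ISOTOPY}
Let $g_s$, $s\in[0,1]$, be a smooth path of Ricci-positive metrics on a closed manifold $N^d$, and let $\nu>0$. Then the cylinder over $N$ has a Ricci-positive metric for which one boundary component is a $(g_0,\nu)$-end and the other is convex and homothetic to $g_1$.
\end{lemma}
\begin{proof}
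We may assume that the path is constant near its endpoints. On $[1,e^{1/\delta}]\times N$ consider $dt^2+\sigma^2t\,g_{\delta\log t}$. The slices have shape operator $\frac1{2t}(\mathrm{id}+O(\delta))$. Hence $\Ric(\partial_t,\partial_t)=(d/4+O(\delta))t^{-2}$, the tangential Ricci curvatures are at least $c\sigma^{-2}t^{-1}-Ct^{-2}$ with $c>0$, and the mixed terms are $O(\delta\sigma^{-1}t^{-3/2})$. This is positive definite for small $\sigma,\delta$. At $t=1$ the normalized second fundamental form is $-\sigma/2$.
\end{proof}

\begin{proposition}[{\cite[Theorem 2.5]{Bu20}, see \cite[Proposition 4.1]{Re23}}]\label{P:CORE}
Let $a,b\geq2$ and $K>1$. For all small $\nu>0$ there is a core metric on $D^{a+1}\times S^{b+1}$ whose boundary is isometric to $K^2ds_a^2+ds_{b+1}^2$ and satisfies $\II\geq-\nu$.
\end{proposition}

\subsection{Thin links}
\begin{definition}
A link in a closed manifold $M^n$, with components of dimensions between $2$ and $n-3$, is \emph{thin} if there is $R\in(0,\pi/2)$ such that for every $\kappa>0$ there is a core metric on $M$ with the following property. The components have tubular neighborhoods, disjoint from each other and from the disc of the core metric, each of which is homothetic to some $S^j(\rho)\times D_R^{n-j}$ with $\rho<\kappa$.
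\end{definition}

To \emph{twist} along a framed sphere $S^j$ means to cut out $S^j\times D^{n-j}$ and glue it back using a map $S^{n-j-1}\to\mathrm{SO}(j+1)$.

\begin{lemma}\label{L:THIN}
After a surgery or a twist along one component of a thin link, the manifold has a core metric and the remaining components form a thin link.
\end{lemma}
\begin{proof}
For a surgery this is Theorem \ref{T:SURGERY}. For a twist, apply (F1) to the $S^j$-bundle over $D_R^{n-j}$, with a connection that matches the original product near the boundary.
\end{proof}

\section{Proof of Theorem \ref{T:LINKS}}\label{S:C}

\begin{definition}
Let $B$ be a compact manifold with a metric $g$ and a smooth function $u>0$. The pair $(g,u)$ is \emph{admissible} if $g+u^2d\tau^2$ is Ricci-positive on $B\times S^1$, that is, if $\Ric_g>u^{-1}\Hess u$ and $\Delta u<0$.
\end{definition}

Convexity of boundary components of $B$ always refers to $g$ alone. If $\Ric_g>0$ and $\Delta v<0$, then $(g,1+\eta v)$ is admissible for small $\eta>0$.

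\subsection{Removing handles}
We begin with a perturbation of the Schwarzschild metric that extends slightly beyond its minimal sphere.

\begin{lemma}\label{L:THROAT}
Let $p\geq2$ and $\gamma\in(0,1)$. There are functions $f,h>0$ on an interval $[t_-,t_+]$ such that $dt^2+f^2ds_p^2+h^2d\tau^2$ is Ricci-positive and
\[f'(t_-)<0,\qquad f'(t_+)>\gamma,\qquad h(t_+)=1,\qquad h'(t_+)>0.\]
\end{lemma}
\begin{proof}
Let $f''=\frac{p-1}2f^{-p}$ with $f(0)=1$, $f'(0)=0$. Then $(f')^2=1-f^{1-p}$, so there is $t_+>0$ with $f'(t_+)>\gamma$. Let $h$ solve
\[h''=-(pf''/f+\eta)h,\qquad h(0)=\kappa,\quad h'(0)=f''(0),\]
and set $V=f''h-f'h'$. The Ricci curvatures in the directions of $t$, $S^p$ and $\tau$ are
\[\eta,\qquad \frac{V}{fh},\qquad \eta+\frac{pV}{fh}.\]
For $\eta=\kappa=0$ we have $h=f'$. For $\eta=0$ and small $\kappa>0$ we therefore have $h>0$ on $[0,t_+]$ and $h'(t_+)>0$, and the Wronskian $V$ is the positive constant $\kappa f''(0)$. These inequalities persist on $[t_-,t_+]$ for $t_-<0$ close to $0$, and then for small $\eta>0$. Finally, divide $h$ by $h(t_+)$.
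\end{proof}

\begin{proposition}\label{P:REMOVE}
Let $(g,u)$ be admissible on $B^m$. Let $\Sigma\subseteq B$ be a neatly embedded disc of codimension at least 3 whose boundary lies in convex components of $\partial B$. Then the complement of a tubular neighborhood of $\Sigma$, with corners rounded, has an admissible pair for which all new or modified boundary components are convex. It agrees with $(g,u)$ outside any given neighborhood of $\Sigma$.
\end{proposition}
\begin{proof}
Let $n=m+1$, let $p+1$ be the codimension, and set $G=g+u^2d\tau^2$. After a small isotopy $\Sigma$ meets $\partial B$ orthogonally. Then $\partial\Sigma$ is convex for the induced metric $g_\Sigma$. Choose a function $w>0$ on $\Sigma$ with positive outward derivative along $\partial \Sigma$. Choose tubular coordinates $(x,y)\in\Sigma\times\R^{p+1}$ in which $\partial B$ is given by $x\in\partial\Sigma$ and in which $G$ agrees at $y=0$ with
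\[G_0=g_\Sigma+w(x)^2|dy|^2+u(x,0)^2d\tau^2.\]
Set $r=|y|$. The hypersurface $\{x\in\partial\Sigma\}$ is convex for every metric of the form
\begin{equation}\label{EQ:FORM}
c_1(r)^2(g_\Sigma+w^2dr^2)+c_2(r)^2w^2ds_p^2.
\end{equation}
All metrics below are warped products with fiber the $\tau$-circle, so they come from pairs on $B$.

\smallskip
\noindent\emph{Step 1: Passing to the model $G_0$.}
Let $G_1=G+\chi(r)(G_0-G)$. Here $\chi$ is a logarithmic cutoff function with values in $[0,1]$, equal to $1$ near $0$ and to $0$ for $r\geq r_2$, with $|r\chi'|,|r^2\chi''|\leq\zeta\leq1$. Then $G_1-G_0=O(r)$, the first derivatives of $G_1$ are bounded, and $\Ric(G_1)=O(1/r)$, all uniformly in $r_2$ and $\zeta$. With $\beta=1-1/n$ it follows that
\begin{align*}
\Hess r^\beta&=\beta r^{\beta-2}(|dy|^2-(2-\beta)dr^2)+O(r^{\beta-1}),\\
\Delta r^\beta&=\beta(p-1+\beta)w^{-2}r^{\beta-2}+O(r^{\beta-1}).
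\end{align*}
We insert $\varphi=-\delta r^\beta$, $0<\delta\leq1$, into
\begin{equation}\label{EQ:CONF}
\Ric(e^{2\varphi}G_1)=\Ric(G_1)-(n-2)(\Hess\varphi-d\varphi^2)-(\Delta\varphi+(n-2)|d\varphi|^2)G_1.
\end{equation}
Since $p-1+\beta-(n-2)(1-\beta)>1$, there are $c,r_1>0$, independent of $\delta,r_2,\zeta$, such that
\[\Ric(e^{2\varphi}G_1)\geq\Ric(G_1)+c\,\delta r^{\beta-2}G_1\qquad\text{for }0<r\leq r_1.\]

The second fundamental form of $\partial B$ for $G_1$ differs by $O(r+\zeta)$ from a convex combination of those for $G$ and $G_0$. The normal derivative of $r$ along $\partial B$ is $O(r)$, so the conformal factor contributes $O(r^\beta)$. Hence $\partial B$ stays convex if $r_1$ and $\zeta$ are small.

Now choose $\delta$ so small that $\varphi$ can be cut off on $r_1/2\leq r\leq r_1$, keeping $e^{2\varphi}G$ Ricci-positive and $\partial B$ convex there. Then choose $r_2<r_1/2$ so small that $c\delta r^{\beta-2}$ dominates $\Ric(G_1)$ for $r\leq r_2$. We obtain a Ricci-positive metric on the complement of $\Sigma\times S^1$ that equals $e^{2\varphi}G_0$ for $r\leq2r_3$, for some $r_3>0$.

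\smallskip
\noindent\emph{Step 2: Decreasing the cone angle.}
Multiply the radius of $S^p$ by a function of $r$ that equals $1$ for $r\geq2r_3$ and a constant $\gamma<1$ for $r\leq r_3$. If this function is $C^2$-close to $1$, the Ricci curvature stays positive on $r_3\leq r\leq2r_3$. For $r\leq r_3$ the only effect is to increase the term coming from the intrinsic curvature of $S^p$.

\smallskip
\noindent\emph{Step 3: Creating a convex boundary.}
Take $f,h$ from Lemma \ref{L:THROAT} for this $\gamma$. Define $\varphi_0$ on $[t_-,t_+]$ by
\[\varphi_0(t_+)=0,\qquad \varphi_0'=-\frac{1+t-t_-}{f^ph}.\]
Then $\varphi_0'<0$, and $\Delta\varphi_0<0$ for the metric of that lemma. For small $\lambda>0$ set $r_\lambda=\lambda f(t_+)/\gamma$ and $\mu=\lambda^{(1+\beta)/2}$. Replace the region $r\leq r_\lambda$ by $\Sigma\times[t_-,t_+]\times S^p\times S^1$ with the metric
\begin{equation}\label{EQ:INNER}
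e^{2\varphi(r_\lambda)+2\mu\varphi_0}\left(g_\Sigma+\lambda^2w^2(dt^2+f^2ds_p^2)+u(x,0)^2h^2d\tau^2\right).
\end{equation}

To compute its curvature over $x_0\in\Sigma$, divide by $\lambda^2e^{2\varphi(r_\lambda)}$ and use the coordinates $(x-x_0)/\lambda$ and $\tau/\lambda$. The metric becomes $e^{2\mu\varphi_0}\hat G+O(\lambda)$ in $C^2$, where $\hat G$ is the product of a flat factor and a multiple of the metric of Lemma \ref{L:THROAT}. By \eqref{EQ:CONF} its Ricci tensor is
\[\Ric(\hat G)-\mu\left((n-2)\Hess\varphi_0+(\Delta\varphi_0)\hat G\right)+O(\mu^2+\lambda).\]
The explicit terms are block diagonal. On the flat factor they equal $-\mu(\Delta\varphi_0)\hat G$, and on the other factor they are uniformly positive. Since $\mu^2+\lambda=o(\mu)$, the metric \eqref{EQ:INNER} is Ricci-positive for small $\lambda$.

With $r=r_\lambda+\lambda(t-t_+)$ the two metrics fit together continuously. At $r=r_\lambda$, the logarithmic $r$-derivatives of the conformal factor and of the two warping functions are
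\[O(\lambda^{(\beta-1)/2}),\ \frac{f'(t_+)}{\lambda f(t_+)},\ \frac{h'(t_+)}{\lambda}\quad\text{inside},\qquad
-\delta\beta r_\lambda^{\beta-1},\ \frac{\gamma}{\lambda f(t_+)},\ 0\quad\text{outside}.\]
For small $\lambda$ each inner value exceeds the outer one, so Lemma \ref{L:GLUE} applies. The smoothing \eqref{EQ:SMOOTH} in the variable $r$ preserves the form \eqref{EQ:FORM}, so the face $\{x\in\partial\Sigma\}$ is convex. The face $\{t=t_-\}$ is convex because $\varphi_0'$ and $f'$ are negative there.

Near the corner both faces have defining functions with positive definite Hessian. Their regularized maximum again has positive definite Hessian, and its zero set rounds the corner.
\end{proof}

\subsection{Closing up a circle bundle}
Let $P\to B$ be a principal circle bundle with connection form $\theta$, and let $W\to B$ be its disc bundle.

\begin{proposition}\label{P:CLOSE}
Let $(g,u)$ be admissible and let $Y\subseteq\partial B$ be a union of convex components. For small $\varepsilon>0$ the manifold $P\cup W|_Y$ has a Ricci-positive metric that equals $g+\varepsilon^2u^2\theta^2$ outside a small neighborhood of $W|_Y$.
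\end{proposition}
\begin{proof}
After rescaling the fiber coordinate, $g+\varepsilon^2u^2\theta^2$ is locally of the form $g+u^2(d\tau+\varepsilon A)^2$. This converges smoothly to $g+u^2d\tau^2$. Hence it is Ricci-positive for small $\varepsilon$, and the second fundamental form of $P|_{\partial B}$ converges to
\begin{equation}\label{EQ:II}
\diag(\II_{\partial B},\ \partial_{\mathbf n}u/u),
\end{equation}
where $\mathbf n$ is the outward unit normal.

On $W|_Y$ use a radial coordinate $z\in[0,\pi/4]$ and the metric
\begin{equation}\label{EQ:CAP}
e^{2\varepsilon\psi}g|_Y+2\varepsilon^2u^2(dz^2+\sin^2(z)\,\theta^2),\qquad\psi=\delta(\cos z-\cos(\pi/4)).
\end{equation}
Given $x_0\in Y$, take normal coordinates at $x_0$ and a gauge in which the connection form vanishes at $x_0$. Dilate the coordinates by $1/\varepsilon$ and divide the metric by $\varepsilon^2$. Up to $O(\varepsilon^2)$ in $C^2$ we obtain
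\[(1+2\varepsilon\psi)|dx|^2+(1+2\varepsilon l(x))g_0,\]
where $l$ is linear and $g_0$ is the metric of a round cap. The term with $l$ does not affect the curvature to first order. So the Ricci tensor is
\[\Ric(g_0)-\varepsilon\left((\Delta\psi)|dx|^2+\dim(Y)\Hess\psi\right)+O(\varepsilon^2),\]
which is positive since $\Delta\psi<0$.

The boundary of \eqref{EQ:CAP} is isometric to $P|_Y$ and has second fundamental form $\diag\bigl(-\frac\delta{2u},\frac1{\sqrt2\varepsilon u}\bigr)$. Fix $\delta>0$ with $\frac\delta{2u}<\II_Y$. For small $\varepsilon$, Lemma \ref{L:GLUE} then applies.
\end{proof}

\subsection{Standard links}
Fix $a,b\geq2$ and set $m=a+b+1$. Let $D=D^{b+1}_{\pi/4}$, with metric $g_D$ and center $o$, and let $s$ be the distance from $o$. Fix a reflection of $D$, with fixed disc $D^b$, and let $D^+$ be one half of $D$. We set
\[B_0=S^a\times D^+,\qquad\Lambda=S^a\times D^b\subseteq\partial B_0.\]
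For distinct points $x_i\in\intr(D^+)$ consider the \emph{fibers} $S_i=S^a\times\{x_i\}$, and for each $i$ a small \emph{meridian} $S_i'\cong S^b$ of $S_i$. Any sublink of $\bigcup_i(S_i\cup S_i')$ is called a \emph{standard link}.

\begin{lemma}\label{L:MODEL}
Let $L$ be a standard link and let $\nu>0$. For each component choose a product $\bar g$ of round metrics on the boundary $S^a\times S^b$ of its tubular neighborhood. Remove these neighborhoods and their mirror images from $S^a\times D$. The resulting manifold has a reflection-invariant admissible pair $(g,u)$ such that:
\begin{enumerate}
\item $S^a\times\partial D$ is convex.
\item Every other boundary component is a $(\bar g,\nu)$-end on which $u$ is constant and $\partial_{\mathbf n}u>0$.
\item Near $\Lambda$ we have $g=k(s)^2ds_a^2+g_D$ and $u=1+\eta\cos s$, where $\eta>0$, $k'\geq0$ and $\max k<2\min k$. The restriction of $(g,u)$ to $\Lambda$ is admissible.
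\end{enumerate}
\end{lemma}
\begin{proof}
Everything done at $x_i$ is repeated at its mirror image. Let $k=\rho k_1(s)$, where $k_1$ is non-decreasing, $C^2$-close to $1$ and equal to $1$ near the points $x_i$, and $k_1'(\pi/4)>0$. For all $\rho\leq1$ the metric $k^2ds_a^2+g_D$ and its restriction to $\Lambda$ are Ricci-positive with convex boundary. For both we have $\Delta\cos s<0$.

Let $r$ be the distance from $x_i$. Since $b\geq2$, we have $\Delta r^{-1/2}\leq-\frac18r^{-5/2}$ for small $r$. Add to $\cos s$ a small positive multiple of $r^{-1/2}$, cut off outside a neighborhood of $x_i$, so that the Laplacian stays negative. Then interpolate the summand $\cos s$ to a constant on $R\leq r\leq2R$. This changes the Laplacian by $O(1/R)$. For small $R$, independent of $\rho$, we obtain a function $v$ on $\{r\geq R\}$ with $\Delta v<0$, which is constant on $\{r=R\}$ and satisfies $\partial_rv<0$ there.

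If $L$ consists of fibers, choose $\rho$ small and use Lemma \ref{L:NECK} to replace the regions $\{r\leq R/2\}$ by cylinders with the prescribed ends.

Suppose that $S_i'$ belongs to $L$. A tubular neighborhood of $S_i$, with smaller neighborhoods of $S_i$ and $S_i'$ removed, is $D^{a+1}\times S^b$ with neighborhoods of two spheres $\{*\}\times S^b$ removed. Apply the previous paragraph with $a$ and $b$ interchanged. This gives a Ricci-positive metric on this piece with two prescribed ends and with a convex outer boundary that is a product of round spheres. We prescribe the end of the cylinder at $x_i$ so that this piece can be glued to it. If $S_i$ does not belong to $L$, we prescribe its end so that it can be filled with a convex copy of $S^a\times D$. This defines a Ricci-positive metric $g$.

Let $Q_i$ be the part inside $\{r=R\}$. Solve $\Delta v_i=-1$ on $Q_i$ with $v_i=0$ on $\{r=R\}$ and $v_i=C$ on the ends. By Hopf's lemma, $\partial_{\mathbf n}v_i>0$ on the ends for large $C$. Extend $v$ over $Q_i$ by $v|_{r=R}+\kappa v_i$. For small $\kappa>0$ the derivative $\partial_rv$ jumps downwards at $r=R$, so the smoothing \eqref{EQ:SMOOTH} of $v$ keeps $\Delta v<0$. Now set $u=1+\eta v$ with $\eta$ small.
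\end{proof}

\subsection{Filling the ends}
We will have no control over the length of the circles over the ends. The next lemma provides fillings for every small length, with a constant $\sigma$ that does not depend on it. In the bounds for $\II$, the last entry refers to the circle direction.

\begin{lemma}\label{L:FILL}
There are $\sigma,R>0$, depending only on $a$ and $b$, with the following properties.
\begin{enumerate}
\item Let $\{j,j'\}=\{a,b\}$, $\rho\in(0,1]$, $\bar g=\rho^2ds_j^2+ds_{j'}^2$ and $\ell,c>0$. Then $S^j\times D^{j'+1}\times S^1$ has a Ricci-positive metric with boundary $\bar g+\ell^2d\tau^2$ and $\II\geq\diag(\sigma,-c)$. In it, $S^j\times\{0\}\times\{*\}$ has a tubular neighborhood homothetic to $S^j(\rho')\times D_R^{j'+2}$ with $\rho'\leq\rho$.
\item Let $\bar g=ds_2^2+ds_2^2$, let $\theta$ be the standard connection of the Hopf bundle over the first factor, and let $\ell\in(0,2)$. Then $D^4\times S^2$ has a Ricci-positive metric with boundary $\bar g+\ell^2\theta^2$ and $\II\geq\diag(\sigma,0)$.
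\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $d=a+b\geq4$ and note that $\Ric(\bar g)\geq\bar g$. For $1\leq t\leq T$ consider the collar
\[dt^2+\sigma^2f^2\bar g+h^2d\tau^2,\qquad f=t+\sqrt t,\qquad h=1+\frac1{2\sqrt t}.\]
We have $f\leq2t$, $1<f'\leq\frac32$ and $tf'/f\geq\frac34$. The Ricci curvatures in the directions of $t$ and $\tau$ are therefore
\[-d\frac{f''}f-\frac{h''}h\geq\frac{d-3}{8}\,t^{-5/2},\qquad
-\frac{h''}h-d\frac{f'h'}{fh}\geq\frac{3d-6}{16h}\,t^{-5/2}.\]
The remaining ones are at least $(1-\frac94(d-1)\sigma^2)/(\sigma f)^2$. So the collar is Ricci-positive for small $\sigma$. Its normalized second fundamental form is $\diag(-\frac32\sigma,\frac13\sigma)$ at $t=1$ and $\diag(\sigma f',\sigma fh'/h)$ at $t=T$. The latter is at least $\diag(\sigma,-c)$ for large $T$. Choose the period of $\tau$ so that the normalized circle at $t=T$ has radius $\ell$. The normalized circle at $t=1$ then becomes arbitrarily long as $T\to\infty$.

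Let $D'$ be the ball of angular radius $\pi/4$ in $S^{j'+1}(\sqrt2)$, whose boundary is a unit sphere. Choose radial functions $\chi_1,\chi_2$ on $D'$ that vanish on the boundary, as follows. The function $\chi_1$ is non-decreasing, is constant near the center and has $\partial_{\mathbf n}\chi_1=1$. The function $\chi_2$ is non-increasing with $\Delta\chi_2<0$. On $S^j\times D'\times S^1$ consider
\[\rho^2k_0^2\,ds_j^2+g_{D'}+h_0^2\,d\tau^2,\qquad k_0=1+2\sigma\chi_1,\quad h_0=1+\sigma^2\chi_2.\]
The Ricci curvature in the $\tau$-direction is $-(\Delta h_0+j\langle dk_0,dh_0\rangle/k_0)/h_0>0$. The other Ricci curvatures are positive for small $\sigma$, uniformly in $\rho\leq1$. The second fundamental form is $\diag(2\sigma,1/\sqrt2,O(\sigma^2))$, so for small $\sigma$ this piece can be glued to the collar at $t=1$.

Near the center of $D'$ the metric is the product of $S^j(\rho k_0(0))$ and a Ricci-positive metric that is locally independent of $\rho$, $\ell$ and $c$. Apply (F2) to the second factor in a fixed ball, which is embedded once $T$ is large. This determines $R$.

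\smallskip
(2) Let $f=t+\tanh t$, and consider $dt^2+\sigma^2f^2\bar g+\ell^2\theta^2$ on the interval where $\ell/2\leq\sigma f\leq1$. The form $d\theta$ is half the area form of the first factor. It is coclosed, so the Ricci tensor is diagonal. Its entries in the directions of $t$ and of the circle are $-4f''/f$ and $\ell^2/(8\sigma^4f^4)$. The others are at least
\[\frac{1-12\sigma^2}{\sigma^2f^2}-\frac{\ell^2}{8\sigma^4f^4}\geq\frac{1-24\sigma^2}{2\sigma^2f^2}.\]
The outer boundary is as required. After normalizing, the inner boundary is $S^3(2)\times S^2(1)$ with $\II\geq-2\sigma$. A small perturbation of the product of a spherical cap and $S^2(1)$ is a Ricci-positive metric on $D^4\times S^2$ with this boundary and with $\II>0$. For small $\sigma$ it can be glued in.
\end{proof}

\subsection{Construction of thin links}
Let $B\subseteq D^m$ be as in Theorem \ref{T:LINKS}. We form the boundary connected sum
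\[B'=B\,\natural\,B_0\subseteq D^m\,\natural\,B_0\cong B_0\]
away from $\Lambda$ and from the handles. Let $W\to B'$ be an oriented $D^2$-bundle with circle bundle $P$. If $a=2$, we assume that its Euler number $e_0$ on $S^2\times\{o\}$ is even. If $a>2$, we set $e_0=0$.

The sphere $S_o=S^a\times\{o\}$ in the zero section lies in $\partial W$ and has the tubular neighborhood $W|_\Lambda$. This is a trivial bundle over $S_o$. When $e_0=0$ we give it the product framing.

\begin{proposition}\label{P:MAIN}
Let $L\subseteq\intr(B')$ be a link that is isotopic in $B_0$ to a standard link. Suppose that over each component either $P$ is trivial, or $a=b=2$ and $P$ is the Hopf bundle. Let $Z$ be obtained from $\partial W$ by surgery on $S_o$ and on the 3-spheres lying over the components of the second kind, framed by pulling back the framings in $B_0$. Then sections of $P$ over the components of the first kind form a thin link in $Z$.
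\end{proposition}
\begin{proof}
By isotopy extension we may assume that $L$ is standard. Let $\rho\in(0,1]$ be given. Apply Lemma \ref{L:MODEL} with $\nu=\sigma$ and with the metrics $\bar g$ of Lemma \ref{L:FILL}, using part (1) or (2) according to the kind of the component.

The manifold $B_0$ is obtained from $B'$ by attaching handles of index at least 3, away from $L$ and $\Lambda$. Their cocores have codimension at least 3. We remove the cocores and their mirror images by Proposition \ref{P:REMOVE}, starting with the last handle. The result is an admissible pair on the double along $\Lambda$ of the complement in $B'$ of a tubular neighborhood of $L$. All boundary components other than the ends are convex.

Choose a reflection-invariant connection on the double of $P$. Near each end we take it to be the trivial or the Hopf connection. Near $\Lambda$ we take the pullback of a homogeneous connection over $S^a$. Apply Proposition \ref{P:CLOSE} to the convex components. By \eqref{EQ:II}, for small $\varepsilon$ each remaining boundary component has normalized second fundamental form greater than $\diag(-\sigma,c)$ for some $c>0$. We can therefore close it with the corresponding filling from Lemma \ref{L:FILL}.

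Now cut along the fixed set $N=\partial(W|_\Lambda)$ of the reflection, which is totally geodesic. One half is $Z$ with the piece $D^{a+1}\times S^{b+1}$ of the surgery on $S_o$ removed. In it, the sections over the components of the first kind have neighborhoods homothetic to $S^j(\rho')\times D_R^{j'+2}$ with $\rho'\leq\rho$. By Lemma \ref{L:MIRROR} below, the metric on $N$ is joined by a path of Ricci-positive metrics to $K^2ds_a^2+ds_{b+1}^2$ with $K>1$. We make $N$ convex by a small conformal change, attach the cylinder of Lemma \ref{L:ISOTOPY}, and then attach the core of Proposition \ref{P:CORE}. This gives a core metric on $Z$. Since $\rho$ was arbitrary and $R$ is fixed, the link is thin.
\end{proof}

\begin{lemma}\label{L:MIRROR}
In the preceding proof we can arrange that the metric on $N$ is joined by a path of Ricci-positive metrics to $K^2ds_a^2+ds_{b+1}^2$, with $K>1$, in the trivialization given by the framing of $S_o$.
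\end{lemma}
\begin{proof}
In the proof of Proposition \ref{P:CLOSE}, use \eqref{EQ:SMOOTH} in normal collars, and extend tensors by a fixed linear extension operator in the variable $y$. The smoothing then commutes with the reflection and with restriction to $N$. So the metric on $N$ is the result of the same construction for the admissible pair on $\Lambda$, and it is Ricci-positive for small parameters. It has the form
\[ds^2+f_1(s)^2ds_{b-1}^2+f_2(s)^2\theta^2+k(s)^2ds_a^2,\qquad s\in[0,s_0].\]

Before smoothing, $f_1=\sin s$ and $f_2=\varepsilon(1+\eta\cos s)$ for $s\leq\pi/4$, and for $s\geq\pi/4$ the functions are given by \eqref{EQ:CAP}. On both open intervals $f_1''$ and $f_2''$ are negative, and $f_1'$ and $f_2'$ jump downwards at $\pi/4$. As in the proof of Lemma \ref{L:GLUE}, the smoothing keeps $f_1'',f_2''<0$. It also keeps $k'\geq0$, and $\max k\leq2\min k$ for small $\varepsilon$. In particular $f_1'\geq0\geq f_2'$, and the metric
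\[g_F=ds^2+f_1^2ds_{b-1}^2+f_2^2d\tau^2\]
on the fiber $S^{b+1}$ of $N\to S^a$ has positive sectional curvature.

We first deform $k$ to a constant. Set $E=e_0^2f_2^2/8$ and $Q(k)=k\Delta k+(a-1)|dk|^2$, computed with respect to $g_F$. The Ricci tensor has no mixed terms. The horizontal Ricci curvature is
\[k^{-2}\left(a-1-Q(k)-E/k^2\right).\]
The vertical part is $\Ric(g_F)-a\,k^{-1}\Hess k$, plus $E/k^4$ in the circle direction. In that direction $\Hess k$ equals $k'f_2'/f_2\leq0$, so $\Ric(g_F)-a\,k^{-1}\Hess k$ is itself positive definite.

Let $k_\lambda=\lambda k+(1-\lambda)\max k$ for $\lambda\in[0,1]$. Then $k_\lambda^{-1}\Hess k_\lambda$ is $k^{-1}\Hess k$ times a factor in $[0,1]$, so the vertical part stays positive. Further, $t=\lambda k_\lambda/k$ lies in $[\lambda^2,1]$, so $Q(k_\lambda)\leq tQ(k)$. Hence
\[a-1-Q(k_\lambda)-\frac E{k_\lambda^2}\geq(1-t)\Big(a-1-\frac E{k^2}\Big)+t\Big(a-1-Q(k)-\frac E{k^2}\Big),\]
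which is positive because $E=O(\varepsilon^2)$.

Once $k$ is constant, the same formulas allow us to increase it arbitrarily. By (F1) we may then follow any path of circle-invariant Ricci-positive fiber metrics. We interpolate $(f_1,f_2)$ linearly to the warping functions of a round metric on $[0,s_0]$. This preserves concavity, and hence positive curvature. Finally, again by (F1), we deform the $\mathrm{SO}(b+2)$-connection linearly to the flat connection of the given trivialization, and rescale.
\end{proof}

The next lemma produces links to which Proposition \ref{P:MAIN} applies. The symbol $\#$ denotes the componentwise connected sum of oriented links.

\begin{lemma}\label{L:POSITION}
Let $L_0\subseteq B_0$ be a standard link, and let $L_1\subseteq\intr(B)$ be a link whose components correspond to those of $L_0$ and have the same dimensions. Then there is a link $L_2$ in a ball in $B$ such that $L_1\#L_2\#L_0\subseteq B'$ is isotopic to $L_0$ in $D^m\natural B_0$. If $L_1$ is trivial in $D^m$, then $L_2$ can be omitted.
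\end{lemma}
\begin{proof}
By Haefliger \cite{Ha66}, isotopy classes of links of codimension at least 3 in $S^m$ form a group under $\#$, and the sum does not depend on the connecting arcs. Let $L_2$ be the inverse of $L_1$, and choose the arcs in $B$. Then $L_1\#L_2$ bounds disjoint discs in $D^m$. By general position their interiors miss the arcs leading to $L_0$, so the discs provide the isotopy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:LINKS}]
Let $b=m-a-1$ and extend $W$ trivially over $B_0$. This changes $\partial W$ by a connected sum with $S^a\times S^{b+2}$. By Lemma \ref{L:POSITION}, Proposition \ref{P:MAIN} applies to $L\#L_0$, where $L_0$ consists of fibers. Surgery on $S_o$ turns the new summand into a standard sphere, in which the constant sections over $L_0$ form a trivial link. Sections of a circle bundle over $S^a$ are unique up to isotopy. Hence $\tilde L$ is thin in the original manifold $\partial W$, and the claim follows from Lemma \ref{L:THIN}.
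\end{proof}

\section{Proof of Theorems \ref{T:SIX} and \ref{T:SEVEN}}\label{S:AB}

\subsection{The disc bundle}\label{SS:SETUP}
From now on $a=2$ and $m\in\{5,6\}$. Let $F$ be a finitely generated free abelian group with a homomorphism $w\colon F\to\Z/2$. We call $y\in F$ \emph{even} or \emph{odd} according to the value $w(y)$.

Let $B_1$ be a boundary connected sum of copies of $S^2\times D^{m-2}$ with $H_2(B_1)=F$. If $m=6$, we also allow summands $S^3\times D^3$. Set $B=B_1\natural(S^2\times D^{m-2})$. Attaching cancelling handles of indices 3 and 4 turns $B$ into a disc. For $B'=B\natural B_0$ we have
\[H_2(B')=F\oplus\Z v_1\oplus\Z v_0,\]
where $v_1$ comes from the additional summand and $v_0=[S_o]$.

Let $W\to B'$ be a disc bundle whose Euler class $e$ reduces to $w$ on $F$ and satisfies $e(v_0)=e(v_1)=2$. For $y\in F$ there are unique classes of the form
\[\hat y=y+jv_1+v_0,\qquad\check y=y+j'v_1\]
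on which $e$ takes the value $0$ if $y$ is even and $1$ if $y$ is odd. In particular, $\hat0=v_0-v_1$. The classes $v_0$ and $v_1$ only serve to adjust Euler numbers. They will be killed by surgery on $S_o$ and on a sphere representing $\hat0$.

In a simply-connected manifold of dimension at least 6, a link of 2-spheres is determined up to isotopy by the homology classes of its components, by general position. Since $\pi_2(\mathrm{SO}(q))=0$, the result of surgery on such a link does not depend on the framing.

\subsection{Dimension 6}
Let $M$ be a closed, oriented, simply-connected 6-manifold for which $F=H_2(M)$ is free, and let $w=w_2(M)$. The cup product defines a symmetric trilinear form $\mu$ on $F^*=H^2(M)$, and $p_1(M)$ is dual to a class $p\in F$. By Wall \cite{Wa66} and Jupp \cite{Ju73}, the data $(F,w,\mu,p)$ and $b_3(M)$ determine $M$ up to diffeomorphism. Every isomorphism of these data is induced by a diffeomorphism; see also \cite{Zh00}.

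For all $\alpha,\beta\in F^*$ and every integral lift $\omega\in F^*$ of $w$ we have
\begin{align}
\mu(\alpha,\alpha,\beta)+\mu(\alpha,\beta,\beta)&\equiv\mu(\omega,\alpha,\beta)\mod2,\label{EQ:WU}\\
\mu(\omega,\omega,\omega)&\equiv\omega(p)\mod48.\label{EQ:INDEX}
\end{align}
The first congruence is the Wu formula. The second is the integrality of the index of the spin$^c$ Dirac operator.

For $y$ even and $x$ odd we define pairs $(\mu,p)$ by
\[A(y)=(y\otimes y\otimes y,\ 4y),\qquad C(x,y)=(x\otimes x\otimes y+x\otimes y\otimes x+y\otimes x\otimes x,\ 3y).\]
These are the images of the invariants of $\C P^3$ and $\C P^2\times S^2$ under homomorphisms to $F$ that respect $w_2$. They therefore satisfy \eqref{EQ:WU} and \eqref{EQ:INDEX}. Both change sign when $y$ does.

\begin{lemma}\label{L:GENERATE}
Every pair $(\mu,p)$ satisfying \eqref{EQ:WU} and \eqref{EQ:INDEX} is a sum of pairs of the form $A(y)$ and $C(x,y)$.
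\end{lemma}
\begin{proof}
If $w=0$, let $y_1,\dots,y_r$ be a basis of $F$ and set $\omega=0$. Otherwise choose a basis $x,y_1,\dots,y_r$ with $x$ odd and all $y_i$ even, and let $\omega$ be the dual basis vector of $x$. By \eqref{EQ:WU} the bilinear form $\mu(\omega,\cdot,\cdot)$ is even. For the pairs
\[A(2x)-C(x,2x),\qquad C(x,y_i),\qquad C(x+y_j,y_i)-C(x,y_i)\]
this form equals $2x\otimes x$, $x\otimes y_i+y_i\otimes x$ and $y_i\otimes y_j+y_j\otimes y_i$, respectively. These generate all even forms. So in both cases we may assume $\mu(\omega,\cdot,\cdot)=0$.

Now $\mu$ is determined by its coefficients $\mu_{ijk}$ with respect to the $y_i$, and $\mu_{iij}\equiv\mu_{ijj}\bmod2$ by \eqref{EQ:WU}. Subtracting multiples of $A(y_i+y_j+y_k)$, then of $A(y_i\pm y_j)$, and then of $A(y_i)$, we achieve $\mu=0$. Then \eqref{EQ:INDEX}, applied to all lifts of $w$, shows that $p=24y$ with $y$ even. Finally, $(0,24y)=8A(y)-A(2y)$.
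\end{proof}

\begin{lemma}\label{L:TORSION}
Every closed, simply-connected 6-manifold $M$ is obtained by surgery on a link of 2-spheres from a closed, simply-connected manifold $M'$ with $H_3(M')=0$ and $H_2(M')$ free.
\end{lemma}
\begin{proof}
By \cite[Theorem 1]{Wa66}, $M$ is the connected sum of copies of $S^3\times S^3$ and a manifold with finite $H_3$. The former summands arise from surgery on null-homotopic 2-spheres, so we may assume that $H_3(M)$ is finite.

By the Hurewicz theorem and the Whitney trick, generators of $H_3(M)$ are represented by disjoint embedded 3-spheres. Their normal bundles are trivial since $\pi_2(\mathrm{SO}(3))=0$. Let $U$ be the complement of their tubular neighborhoods. Since $H_4(M,U)=0$ and $H_3(M,U)$ is free, we have $H_3(U)\cong H_3(M)$. Surgery on the spheres therefore gives a simply-connected manifold $M'$ with $H_3(M')=0$. By duality $H_2(M')$ is free. Reversing the surgeries proves the claim.
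\end{proof}

\begin{proof}[Proof of Theorem \ref{T:SIX}]
Let $M'$ be as in Lemma \ref{L:TORSION}, with invariants $(F,w,\mu,p)$. The 2-spheres in that lemma represent even classes $z_l\in F$. By Lemma \ref{L:GENERATE} we can write
\[(\mu,p)=\sum_iC(x_i,y_i)+\sum_jA(y_j').\]
We use Subsection \ref{SS:SETUP} with $m=5$. By general position, any classes in $H_2(B)$ are represented by a link. Hence Lemma \ref{L:POSITION} gives a link $L\subseteq B'$, isotopic in $B_0$ to a standard link, that consists of
\begin{itemize}
\item fibers $T_i$ representing $\hat x_i$, and their meridians $T_i'$ representing $\pm\check y_i$;
\item further fibers representing $\hat0$, $\hat y_j'$ and $\hat z_l$.
\end{itemize}
The signs will be fixed below. The bundle $P$ is the Hopf bundle over each $T_i$ and is trivial over the other components, which we identify with their sections.

We modify $\partial W$ as follows:
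\begin{enumerate}
\item We perform surgery on the 3-spheres $P|_{T_i}$.
\item We twist along the spheres representing $\hat y_j'$ by generators of $\pi_3(\mathrm{SO}(3))$.
\item We perform surgery on $S_o$, on the sphere representing $\hat0$, and on the $T_i'$.
\end{enumerate}
These operations have disjoint supports. By Proposition \ref{P:MAIN} and Lemma \ref{L:THIN}, the spheres representing $\hat z_l$ form a thin link in the resulting simply-connected manifold $Z$. We now compute the invariants of $Z$.

\smallskip
(1) Let $B^\circ$ be $B'$ with tubular neighborhoods of the $T_i$ removed. Let $Z_0\subseteq\partial W$ be the part lying over $B^\circ$, and let $Z_1=Z_0\cup\bigcup_i(D^4\times S^2)$ be the result of the first operation. Denote by $b_i$ the class of a small meridian of $T_i$. We have $H_3(\partial W)=H_3(B')=0$. Hence both $H_2(Z_0)$ and $H_2(B^\circ)$ are extensions of $H_2(\partial W)=H_2(B')$ by $\bigoplus_i\Z b_i$, and $H_3(Z_0)=0$. It follows that $H_3(Z_1)=0$ and
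\[H_2(Z_1)=H_2(B^\circ)=H_2(B')\oplus\bigoplus_i\Z b_i.\]
Here we define the splitting by mapping to $H_2(B_0\setminus\bigcup T_i)=\Z v_0\oplus\bigoplus\Z b_i$, with $L$ in standard position. Then $S_o$, the other fibers and the parallel copies of the $T_i$ have no $b_i$-components, while $T_i'$ represents $\pm\check y_i+b_i$.

Over the boundary of the neighborhood of $T_i$, the bundle $W$ is $(\C P^2\setminus \intr D^4)\times S^2$. Attach a copy of $D^4\times S^2\times[0,1]$ to $W|_{B^\circ}$ along a collar of each corner $S^3\times S^2$. This gives a bordism from $Z_1$ to a disjoint union of copies of $\C P^2\times S^2$, over which all classes in $H^2(Z_1)$ extend. In the $i$-th copy, $\C P^1$ corresponds to $\hat x_i$ and $S^2$ to $b_i$. By bordism invariance of characteristic numbers, $Z_1$ has the invariants $\sum_i\pm C(\hat x_i,b_i)$, with signs depending only on orientation conventions. Since $B^\circ$ is parallelizable, $w_2(Z_1)$ is the reduction of $e$.

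\smallskip
(2) A twist by a generator of $\pi_3(\mathrm{SO}(3))$ is the fiber sum with the bundle $S^2\to\C P^3\to S^4$. By the Mayer--Vietoris sequence it preserves $H_2$, $w_2$ and the condition $H_3=0$. Attaching $S^2\times D^4\times[0,1]$ gives a bordism from the disjoint union to the fiber sum, over which all classes of degree 2 extend. So, for the appropriate generator, the $j$-th twist adds $A(\hat y_j')$ to the invariants.

\smallskip
(3) The classes $v_0$, $v_0-v_1$ and $\pm\check y_i+b_i$ form a basis of a complement of $F$. Hence $H_2(Z)=F$. Each surgery lowers $b_2$ by 1 and the Euler characteristic by 2, so $b_3(Z)=0$. The trace of the surgeries shows that $w_2(Z)=w$, and that the invariants of $Z$ are the images of the previous ones under the quotient map to $F$. This map sends $\hat y$ to $y$ and $b_i$ to $\mp y_i$.

\smallskip
For the right choice of signs, $Z$ thus has the invariants $(F,w,\mu,p)$. So it is diffeomorphic to $M'$ by a map inducing the identity on $F$. The thin link in $Z$ represents the classes $z_l$, so surgery on it yields $M$. By Lemma \ref{L:THIN}, $M$ has a core metric.
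\end{proof}

\subsection{Dimension 7}
We first recall how links of 3-spheres in a simply-connected 7-manifold $N$ are compared. Suppose that the components of two such links are homotopic. The tracks of the homotopies in $N\times[0,1]$ have intersection numbers $n_{ij}$ for $i\neq j$. If all of these vanish, then the links are isotopic. Indeed, after adding local kinks the self-intersection numbers vanish too, so the Whitney trick gives a concordance. In codimension at least 3 concordance implies isotopy \cite{Hu70}.

Taking the connected sum of the $i$-th and $j$-th components with a two-component link in a ball changes $n_{ij}$ by the linking number of that link, up to a fixed sign. It does not change the other intersection numbers.

\begin{proof}[Proof of Theorem \ref{T:SEVEN}]
By assumption $M=\partial X$, where $X$ is obtained by attaching 4-handles to a manifold $V$ built from handles of index at most 3. Let $K\subseteq\partial V$ be the attaching link. The manifolds $X$, $V$ and $\partial V$ are simply-connected because $M$ is.

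By \cite{Sm62}, $V$ has a handle decomposition with one 0-handle and otherwise only handles of indices 2 and 3. After handle slides, $V$ is therefore obtained from a boundary connected sum $V_1$ of $D^6$-bundles over $S^2$ and copies of $S^3\times D^5$ by attaching 3-handles along linearly independent even classes $z_l\in F=H_2(V_1)$. Here $w=w_2(V_1)$. In the notation of Subsection \ref{SS:SETUP}, with $m=6$, we have $V_1=W|_{B_1}$.

\smallskip
\noindent\emph{Step 1: Realizing the homotopy classes.}
The inclusion $V_1\subseteq V$ is surjective on $H_2$ and $H_3$. By Whitehead's exact sequence $\Gamma(H_2)\to\pi_3\to H_3\to0$, the map
\[\pi_3(B_1)=\pi_3(V_1)\to\pi_3(V)=\pi_3(\partial V)\]
is surjective. Choose preimages of the classes of the components of $K$. The 6-manifold $B_1$ is simply-connected with vanishing intersection form, so by the Whitney trick these preimages are represented by a link $L_1\subseteq\intr(B_1)$. Let $\tilde L_1\subseteq\partial V_1$ be a section of $P$ over $L_1$. By general position it misses the 3-handles. It is then a link in $\partial V$ whose components are homotopic to those of $K$.

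\smallskip
\noindent\emph{Step 2: Correcting the linking numbers.}
We use an analogue of the blow-up move of Kirby calculus. Given $i\neq j$, add a summand $S^3\times D^3$ to $B_1$, and let $s_0,s_1,s_2$ be parallel copies of its core sphere. Add $s_0$ to $L_1$ as a new component. Take the connected sum of the $i$-th component with $s_1$, and of the $j$-th component with $s_2$.

The manifold $\partial V$ is replaced by $\partial V\#(S^3\times S^4)$, and the sections over $s_0,s_1,s_2$ have the form $S^3\times\{*\}$. Perform surgery on the section over $s_0$ with a framing $T\colon S^3\to\mathrm{SO}(4)$ of Euler number $\pm1$. The gluing map $(x,y)\mapsto(x,T_xy)$ extends over $S^3\times D^4$, so the new summand becomes the standard $S^7$. In it the other two spheres are the graphs of $x\mapsto T_xy_1$ and $x\mapsto T_xy_2$ over an unknotted 3-sphere, for two points $y_1\neq y_2$. Their linking number is $\pm1$.

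We thus recover $\partial V$, with $n_{ij}$ changed by $+1$ or $-1$ as we wish. After finitely many such moves the original components become isotopic to $K$, and we give them the framings of the 4-handles. Consequently, for the enlarged $B_1$, $V_1$ and $L_1$, the manifold $M$ is obtained from $\partial V_1$ by surgery on 2-spheres representing the $z_l$ and on $\tilde L_1$, with suitable framings.

\smallskip
\noindent\emph{Step 3: Making the link thin.}
We apply Lemma \ref{L:POSITION} with $a=2$ and $b=3$. The standard link $L_0$ contains one meridian for each component of $L_1$, but not the corresponding fibers, so these meridians form a trivial link. It also contains one fiber for each of the classes $\hat0$ and $\hat z_l$. We obtain a link $L\subseteq B'$, isotopic to $L_0$ in $B_0$, whose 2-spheres represent $\hat0$ and $\hat z_l$. Its 3-spheres are isotopic to the sum of $L_1$ and a link in a 6-ball. Inside a 7-ball, the latter link has vanishing linking numbers. So the sections over the 3-spheres of $L$ are isotopic to $\tilde L_1$ in
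\[\partial W=\partial V_1\,\#\,(S^2\times S^5)\,\#\,(S^2\times S^5).\]

The bundle $P$ is trivial over $L$. By Proposition \ref{P:MAIN}, the sections over $L$ are thin after surgery on $S_o$. We also perform surgery on the sphere representing $\hat0$. Isotopies of 2-spheres generically miss the 3-spheres, so these two surgeries remove the two summands $S^2\times S^5$ without affecting $\tilde L_1$. We are left with a thin link in $\partial V_1$ that consists of $\tilde L_1$ and of 2-spheres representing the $z_l$. By Step 2 and Lemma \ref{L:THIN}, $M$ has a core metric.
\end{proof}

\end{document}
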